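\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\AC}{\mathcal A}
\newcommand{\IC}{\mathcal I}
\newcommand{\NC}{\mathcal N}
\newcommand{\UC}{\mathcal U}
\newcommand{\XC}{\mathcal X}
\newcommand{\YC}{\mathcal Y}
\newcommand{\ZC}{\mathcal Z}
\newcommand{\Bd}{\mathcal B_{\mathrm{diag}}}
\newcommand{\Wd}{\mathcal W_{\mathrm{diag}}}
\newcommand{\Gd}{\mathcal G_{\mathrm{diag}}}
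\newcommand{\CAT}{\mathrm{CAT}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Diagrammatics for Dehn fillings of braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Divide an arbitrary Artin braid group by powers of the central elements of its irreducible parabolic subgroups of finite type. We present the 2-group of the quotient by planar diagrams, extending the presentations of Elias and Williamson for Coxeter groups and braid groups. The powers of the generators are unrestricted, and the powers in higher rank must exceed a constant depending only on the Coxeter system. The underlying topological statement holds in every dimension: the quotient acts properly on a contractible branched cover of a wonderful model.
\end{abstract}

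\maketitle

\section{Introduction and preliminaries}

\subsection{Periodic functors}

Suppose that a braid group acts on a category, and that a power of a generator, or of the full twist on some of the strands, acts by a functor isomorphic to the identity. Up to isomorphism of functors, the action then factors through a quotient group $G$. Whether it factors strictly is a finer question. A strict action of $G$ is a monoidal functor out of $\Omega G$, the monoidal category whose objects are the elements of $G$ and whose morphisms are identities. To construct such functors one wants a small presentation of $\Omega G$.

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $B_W$ be its braid group. Elias and Williamson \cite{EW} present $\Omega B_W$ by a category $\Bd$. Its objects are words in $S\cup S^{-1}$. Its morphisms are oriented planar graphs with $2m_{ss'}$-valent vertices, modulo isotopy, cancellation, and one Zamolodzhikov relation for each finite standard parabolic subgroup of rank three. The unoriented version $\Wd$ presents $\Omega W$. We extend both theorems to the quotients described above.

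\subsection{Fillings}

A subset $I\subset S$ is \emph{finitary} if $W_I$ is finite. We then write $w_I$ for the longest element and $\Delta_I\in B_W$ for its positive lift. Let $\IC$ be the set of nonempty irreducible finitary subsets. For $I\in\IC$ put $z_I=\Delta_I$ if $w_I$ is central in $W_I$, and $z_I=\Delta_I^2$ otherwise. This element generates the center of $B_{W_I}$. In rank one, $z_s=s$.

\begin{defn}
A \emph{filling} is a function $p\colon\IC\to\{1,2,\dots,\infty\}$ such that $p_s\ge2$ for $s\in S$, and $p_I=p_{I'}$ whenever $W_I$ and $W_{I'}$ are conjugate. Its group is
\[ G=B_W\big/\langle\!\langle\, z_I^{p_I} : p_I<\infty\,\rangle\!\rangle . \]
For $J\subset S$, let $G_J$ be the group defined in the same way from $(W_J,J)$.
\end{defn}

The relations of rank one may leave nothing further to fill. To measure this, give the mirror $H$ of a conjugate of $s$ the weight $k_H=1-2/p_s$, and put
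\[ c_I=\frac1{|I|}\sum_{H\text{ a mirror of }W_I}k_H\qquad(I\in\IC). \]

\begin{defn}
Let $I\in\IC$ have rank $n\ge2$. It is \emph{exceptional} if it has type $B_n$, with $p_s=\infty$ on the sign change and $p_s=2$ on the transpositions. It is \emph{fillable} if $c_I\ge1$ and it is not exceptional. A filling is \emph{$N$-deep} if every $I$ of rank at least two with $p_I<\infty$ is fillable and has $p_I\ge N$.
\end{defn}

We will see that if $I$ is not fillable, then the relations of rank one already reduce $B_{W_I}$ to a finite group or to $\Z\wr S_n$. If all $p_s\ge6$, every $I\in\IC$ of rank at least two is fillable.

\begin{ex}
If $p_I=\infty$ in ranks at least two, then $p$ is $N$-deep for every $N$. These fillings give $B_W$, $W$, and the Shephard groups between them. In type $A$, a general filling also kills powers of Dehn twists about curves surrounding three or more punctures.
\end{ex}

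\subsection{Earlier work}

The braid group theorem of \cite{EW} is equivalent to the vanishing of $\pi_2$ of the Salvetti complex, which is quoted there from work of Digne and Michel. The analogue for braid monoids is in \cite{GGM}. Versions in all dimensions exist for both groups in \cite{EW}. For $W$ this is the resolution of De Concini and Salvetti \cite{DS}. For $B_W$ it is the $K(\pi,1)$-conjecture, whose proof appears in the recent preprint \cite{OA}. We do not use these results.

For other quotients the literature is more limited. Goldman \cite{G1,G2} constructs $\CAT(0)$ complexes for two classes of Shephard groups, and \cite{PST} proves embedding of parabolic subgroups for certain classes. Quotients of mapping class groups by large powers of Dehn twists were studied by Dahmani \cite{Da}. Panov \cite{Pan} proved asphericity for highly branched covers of blown-up line arrangements. We know of no earlier coherence theorem for the groups $G$ in general.

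\subsection{Results}

Fix a positive word for each $z_I$. Let $I\in\IC$ and $s\in S$, and suppose that $J=I\cup\{s\}$ is finitary. If $s\in I$, put $u_{I,s}=s$ and $I'=I$. Otherwise let $u_{I,s}$ be a reduced word for $w_Iw_J$, and put $I'=w_JIw_J$. These words are the usual elementary ribbons. They satisfy $z_Iu_{I,s}=u_{I,s}z_{I'}$ in the positive braid monoid.

\begin{defn}
Let $\Gd$ be obtained from $\Bd$ as follows. For each $I$ with $p_I<\infty$, add a vertex $\varepsilon_I\colon z_I^{p_I}\to\mathbf 1$ and its two-sided inverse, and continue to take diagrams up to isotopy. For each $s$ with $I\cup\{s\}$ finitary, impose the \emph{sliding relation}
\begin{equation}\label{slide}
\varepsilon_I\otimes\id_u=(\id_u\otimes\,\varepsilon_{I'})\circ\beta,\qquad u=u_{I,s},
\end{equation}
where $\beta\colon z_I^{p_I}u\to uz_{I'}^{p_I}$ is any chosen sequence of braid moves.
\end{defn}

Thus the new vertex can be pulled through the strands of $u$. For $I=\{s\}$ and $u=s$, the relation says that the $p_s$-valent vertex is invariant under rotation.

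\begin{thm}\label{main}
There is a constant $N$, depending only on $(W,S)$, such that for every $N$-deep filling the evident monoidal functor $\Gd\to\Omega G$ is an equivalence.
\end{thm}

\begin{cor}
For such a filling, a strict action of $G$ on a category is the same as an action of $\Bd$, together with cyclic isomorphisms from the functors $z_I^{p_I}$ to the identity which satisfy the finitely many equations \eqref{slide}.
\end{cor}

\begin{remark}
For $p\equiv\infty$ we have $\Gd=\Bd$. For $G=W$, forget orientations and send $\varepsilon_s$ to a cap. Then \eqref{slide} becomes an isotopy or a cancellation of two vertices, and we obtain a full, essentially surjective functor $\Gd\to\Wd$. So Theorem \ref{main} contains both theorems of \cite{EW}.
\end{remark}

Theorem \ref{main} concerns $\pi_2$. We prove the corresponding statement for all homotopy groups. Let $U\subset V_\R$ be the interior of the Tits cone, let $\UC=U+iV_\R\subset V$, and let $M\subset\UC$ be the complement of the mirrors. Then $M/W$ is homotopy equivalent to the Salvetti complex and has fundamental group $B_W$; see \cite{Par}. Let $\widetilde M\to M/W$ be the covering with group $G$.

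By a \emph{flat} we mean the fixed space $L$ of a conjugate of some $W_I$ with $I\in\IC$, and we write $c_L=c_I$ and $p_L=p_I$. Following De Concini and Procesi \cite{DP}, let
\[ \YC=\text{the closure of $M$ in }\ \UC\times\prod_{c_L\ge1}\PP(V/L). \]
Over the open subset of $\YC/W$ where its local monodromy is finite, $\widetilde M$ extends uniquely to a normal branched cover $\ZC$. The group $G$ acts properly on $\ZC$.

\begin{thm}\label{contractible}
For every $N$-deep filling, $\ZC$ is a contractible complex manifold, and $G_J\to G$ is injective for every finitary $J$.
\end{thm}

For $G=W$ we have $\ZC=\UC$, and for $G=B_W$ this is the $K(\pi,1)$-conjecture. Fillings in higher rank produce compact examples. Suppose that $W$ is finite and irreducible of rank at least two, and that all $p_I$ are finite and at least $\max(N,6)$. The proof shows that the fiber of $\ZC$ over the origin is a contractible manifold. Its quotient by $G$ is the projective wonderful model modulo $W$, which is therefore a compact aspherical orbifold.

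\subsection{Organization of the paper}

Part 1 concerns the flat cone metrics of Couwenberg, Heckman and Looijenga \cite{CHL}, which we recall in \S\ref{sec-dunkl}. In \S\ref{sec-contraction} we show that closing up the cone angles can be realized by maps which shorten every path on the unit sphere.

Part 2 applies this to fillings. In \S\ref{sec-finite} we show that for finite $W$ the completion of $\widetilde M$ is $\CAT(0)$. The rate of shortening also shows that $z_I^{p_I}$ moves every point far, and this carries the induction through a filling. We prove Theorem \ref{contractible} in \S\ref{sec-manifold} and Theorem \ref{main} in \S\ref{sec-diag}.

The strategy of deducing asphericity from $\CAT(0)$ completions is due to Allcock \cite{Al} and was developed by Panov and Petrunin \cite{PP}; they conjectured the curvature bound for $p\equiv\infty$. The passage to infinite $W$ follows Charney and Davis \cite{CD}.

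\subsection{Further directions}

Some depth hypothesis is necessary. Take type $A_3$, with $p_s=\infty$, with $p_I=1$ in type $A_2$, and with $p_S$ even. By point pushing on the five-punctured sphere, $z_S^2$ is a product of four conjugates of the three-strand full twist. Hence there is a closed diagram with exactly one vertex $\varepsilon_S$. Every relation preserves the signed number of these vertices, so this diagram is nontrivial.

Our constant $N$ comes from a compactness argument. We do not determine its least value, and we do not know whether it can be taken independent of $W$.

\part{Flat cones}

\section{Dunkl metrics}\label{sec-dunkl}

In Part 1 the group $W$ is finite, and $V$ is its complexified reflection representation. Lemmas \ref{chart} and \ref{form} are essentially in \cite[\S\S2--3]{CHL}. We include proofs because we need the dependence on parameters.

\subsection{The connection}

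For a mirror $H=\ker\alpha_H$, let $P_H$ be the orthogonal projection onto $H^\perp$. For a $W$-invariant function $\kappa\ge0$ on the mirrors, put
\[ \Theta^\kappa_XY=\sum_H\kappa_H\frac{\alpha_H(X)}{\alpha_H}P_HY,\qquad \nabla=d-\Theta^\kappa. \]
This is the Dunkl connection on $M$. It is flat and torsion free \cite[\S2]{CHL}. If $W$ is irreducible, $\sum\kappa_HP_H$ is a scalar $c(\kappa)$, and the Euler field $E$ satisfies $\Theta^\kappa_E=c(\kappa)$ and $\nabla E=1-c(\kappa)$. We call $\kappa$ \emph{elliptic} if $c(\kappa)<1$ on each irreducible factor. This property passes to parabolic subgroups.

Let $x_0\in V$ have stabilizer $W_0$. Write $V=V_0\oplus L$, where $L$ is the fixed space, and let $\Theta_0$ be the part of $\Theta^\kappa$ coming from mirrors through $x_0$.

\begin{lemma}\label{chart}
If $\kappa$ is elliptic for $W_0$, there is a $W_0$-equivariant biholomorphic germ $\Psi\colon(V,x_0)\to(V_0\times L,0)$, tangent to the identity, which carries $\nabla$ to $d-\Theta_0$. It is analytic in $\kappa$, and it is real if $x_0$ is real.
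\end{lemma}

\begin{proof}
Move the origin to $x_0$, let $E_0$ be the Euler field there, and put $P=\sum_{H\ni x_0}\kappa_HP_H$. Then $\Theta^\kappa_{E_0}=P+O(x)$ is holomorphic. The eigenvalues of $P$ lie in $[0,1)$, so $j-P$ and $j-\ad P$ are invertible for integers $j\ge1$. Hence the regular singular equations
\[ \nabla_{E_0}A=0,\quad A(0)=1-P,\qquad\nabla_{E_0}a=AE_0,\quad a(0)=0 \]
determine a holomorphic endomorphism $A$ and a holomorphic vector field $a=E_0+O(x^2)$.

The 1-form $\nabla A$ is covariantly closed and vanishes on $E_0$, so its covariant Lie derivative along $E_0$ is zero. Its homogeneous part of degree zero is $[\Theta_0,P]=0$. A lowest nonzero part, of degree $j\ge1$, would be killed by $j-\ad P$. Thus $\nabla A=0$. Since $\nabla$ is torsion free, the same argument with $j-P$ gives $\nabla a=A$. Therefore the flow of $a$ preserves $\nabla$.

Let $\Psi=\lim_{\tau\to\infty}e^\tau\exp(-\tau a)$ be the Poincar\'e linearization of $a$. The pullbacks of $\nabla$ by the dilations $e^{-\tau}$ converge to $d-\Theta_0$, so $\Psi$ has the required property.
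\end{proof}

\subsection{The metric}

In rank one, $h_\kappa=|x|^{-2\kappa}|dx|^2$ is parallel. For $W$ irreducible of rank at least two, let $\AC$ be the convex set of $\kappa$ which have $c(\kappa)\le1$ and are elliptic for all proper parabolic subgroups.

\begin{lemma}\label{form}
There are $W$-invariant parallel Hermitian forms $h_\kappa$, analytic in $\kappa\in\AC$. If $c(\kappa)<1$, then $h_\kappa$ is positive definite and unique up to a scalar. If $c(\kappa)=1$, it is positive semidefinite with kernel $\C E$.
\end{lemma}

\begin{proof}
Put $\phi_s=\pi\kappa_s/2\in[0,\pi/2)$. By Lemma \ref{chart}, the holonomy of $s\in B_W$ on parallel fields over the real chamber is
\[ \rho_s=1-(1+e^{2i\phi_s})\,e_s\otimes f_s, \]
where $e_s$ is a real vector, $f_s$ is a real covector, and $f_s(e_s)=1$. Put $a_{ss'}=f_s(e_{s'})$. The same lemma shows that $a_{ss'}=0$ if $m_{ss'}=2$, and reduces the computation of $a_{ss'}a_{s's}$ for $m=m_{ss'}\ge3$ to rank two.

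The holonomy along a circle $e^{i\theta}x$ is the scalar $e^{2\pi ic(\kappa)}$. In rank two this holonomy is $(\rho_s\rho_{s'})^m$, so the ratio of the eigenvalues of $\rho_s\rho_{s'}$ is independent of $\kappa$. Computing the trace gives
\[ 2a_{ss'}a_{s's}\cos\phi_s\cos\phi_{s'}=\cos(\phi_s-\phi_{s'})+\cos(2\pi/m)>0. \]
(For $m=3$, note that $\phi_s=\phi_{s'}$.) The Coxeter graph is a tree, so we can rescale the $e_s$ and $f_s$ analytically to make $(a_{ss'})$ symmetric.

This matrix is positive definite at $\kappa=0$. If it is singular, the holonomy fixes a nonzero vector or covector, which is impossible for $0<c(\kappa)<1$. So it is definite for $c(\kappa)<1$. For $c(\kappa)=1$ it is semidefinite, of corank at most one by Perron--Frobenius.

The $e_s$ form a basis even when $c(\kappa)=1$. Otherwise there is a nonzero invariant parallel 1-form. It extends holomorphically to $V$ by Lemma \ref{chart} and Hartogs' theorem, and it is invariant under dilations since $\nabla E=0$. This is impossible.

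Define $h_\kappa(e_s,e_{s'})=a_{ss'}$. A form $h$ is invariant exactly when each $h(\cdot,e_s)$ is a multiple of $f_s$, and connectedness of the graph forces the multiples to agree. Finally, if $c(\kappa)=1$ then $E$ is parallel and invariant, so all $f_s(E)=0$.
\end{proof}

Decompose $V_0=\bigoplus V_i$ into irreducible factors. In the coordinates $\Psi$, invariance under holonomy makes the $V_i$ and $L$ mutually orthogonal. After composing $\Psi$ with positive scalars on the $V_i$, we have
\[ h_\kappa=\textstyle\bigoplus_i h_{i,\kappa}\oplus b_\kappa, \]
where $b_\kappa$ is a constant form on $L$. We call these coordinates the \emph{chart} at $x_0$.

Suppose that $\kappa$ is elliptic. On each irreducible factor $V_i$ of $V$ put $\nu_i=1-c_i(\kappa)$, and let $R=\sum E_i/\nu_i$ and $r=|R|$. Then $\nabla R=\id$, so $M$ is a flat Riemannian cone with radius $r$. By induction using the charts, its completion is $V$. Let $\delta$ denote the distance to the mirrors.

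\subsection{Estimates}

\begin{lemma}\label{est}
Let $\kappa$ be elliptic, and let $L$ be a Hermitian vector space with trivial action. Let $v$ be an invariant holomorphic vector field, and $f$ an invariant holomorphic function, near the origin of $V\times L$. Then
\[ |x|/r,\quad |v|,\quad |v^V|/r,\quad|\nabla v|,\quad|h(\nabla^2v,R)|,\quad|\nabla^2f| \]
are bounded near the origin. Here $|x|$ is the Euclidean norm on $V$, and $v^V$ is the $V$-component of $v$. The bounds are locally uniform in $\kappa$, $v$ and $f$.
\end{lemma}

\begin{proof}
We prove at the same time that holomorphic 1-forms are bounded. This gives the last bound, because invariance makes $df\circ P_H$ divisible by $\alpha_H$, so that $\nabla^2f$ is holomorphic.

Use induction on the rank. At a point with $r=1$ the stabilizer is smaller, and we apply the inductive hypothesis in its chart. There $R$ is the radial field of the smaller cone plus a bounded combination of constant fields $e$ along the fixed space, and $h(\nabla^2v,e)=\nabla^2h(v,e)$. This gives the bounds on compact subsets of $\{r=1\}$.

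Now use the homotheties $D(x_i,y)=(\epsilon^{1/\nu_i}x_i,\,y_0+\epsilon y)$ for small $\epsilon$. The $V_i$-component of $v$ vanishes where $x_i=0$, and $\nu_i\le1$. Hence the fields $D^*(v-v(0,y_0))$ have uniformly bounded coefficients on compact sets. So do the forms $\epsilon^{-1}D^*\eta$, for $\eta$ a holomorphic 1-form. Applying the bounds at $r=1$ to these gives the bounds at $r=\epsilon$.
\end{proof}

The same induction, by charts and homotheties, shows that $\delta^{-3/2}$ is locally integrable and that $|\alpha_H|\ge\delta^C/C$ on $\{r\le1\}$ for some $C$.

\section{Shrinking the unit sphere}\label{sec-contraction}

Let $W$ be irreducible of rank $n\ge2$. Fix invariant weights $k\ge0$, and put $\Theta=\Theta^k$, $c=c(k)$ and $\nu=\nu(t)=1-tc$. For $t\ge0$ with $\nu>0$, let $\Sph_t\subset M$ be the locus $r=1$ for the metric $h=h_{tk}$.

\begin{thm}\label{shrink}
There are diffeomorphisms $\Sph_0\to\Sph_t$, commuting with $W$ and with scalars of modulus one, such that the pulled back metrics satisfy
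\begin{equation}\label{mono}
\Big(\frac{\nu(t')}{\nu(t)}\Big)^2g_t\le g_{t'}\le g_t\qquad(t\le t').
\end{equation}
If $c>0$ and $k/c\in\AC$, then also
\begin{equation}\label{rate}
g_{t'}\le C_0^2\,\frac{\nu(t')}{\nu(t)}\,g_t,
\end{equation}
where $C_0\ge1$ depends only on $k/c$, and is locally bounded.
\end{thm}

A dot denotes $\partial_t$. Thus $\dot\nabla=-\Theta$. Define $T$ by $\dot h=h(T\cdot,\cdot)$. In a chart $\Psi_t$, let $\Theta_0$ and $T_0$ be the corresponding tensors of the product $V_0\times L$, and let $R_0$ and $r_0$ be the radial field and radius of $V_0$. The field $v=\dot\Psi\circ\Psi^{-1}$ is invariant and holomorphic, and
\begin{equation}\label{local}
\Theta=\Theta_0-\nabla^2v,\qquad T=T_0+\nabla v+(\nabla v)^*,\qquad R=R_0+y+x_0/\nu,
\end{equation}
where $y$ is the coordinate on $L$. Lemma \ref{est} and Cauchy's estimate give $|\nabla^2v|\le C/\delta$. By induction and homogeneity, $|\Theta|\le C/\delta$.

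The theorem rests on the following inequality, which in rank one is an equality.

\begin{prop}\label{key}
For every tangent vector $X$, $\ |h(\Theta_XX,R)|\le\frac c\nu\,|X|^2$.
\end{prop}

At $t=0$ this is the triangle inequality, applied to the sum defining $\Theta$. For $t>0$ the $P_H$ are no longer orthogonal projections. We restore a formula of the same shape by diffusing the mirrors through $M$, an idea suggested by Hamilton's matrix Harnack estimate \cite{Ha}.

\subsection{Weak solutions}

Fix $t$, and work with tensors on $M/W$. Take local unitary flat coordinates $w_l$ with $R=\sum w_l\partial_l$, and put $\Delta=\sum\partial_l\bar\partial_l$. For a covariant tensor $\Pi$ with components $\Pi_{ij\bar m\bar l}$, put
\[ (\dv\Pi)_{ij\bar m}=\sum_l\partial_l\Pi_{ij\bar m\bar l},\qquad(\iota\Pi)_{ij\bar m}=\sum_l\bar w_l\Pi_{ij\bar m\bar l}. \]
Then $\Delta$ commutes with $\dv$, and $\Delta\iota=\iota\Delta+\dv$.

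Near a generic point of a mirror, $V/W$ is the product of a flat space, with coordinates $w'$, and a cone of angle $2\pi/q$, where $q=2/(1-tk_H)\ge2$. Write $w_1=\varrho e^{i\vartheta}$ on the cone. If a component of a tensor has $\sigma$ more indices $1$ than indices $\bar1$, its Fourier modes $e^{ia\vartheta}$ have $a\in q\Z-\sigma$.

\begin{defn}
A \emph{test tensor} is a finite sum of smooth tensors with compact support in $M/W$, and of tensors compactly supported in such charts with components $\varrho^{|a|}e^{ia\vartheta}F(\varrho^2,w')$, where $F$ is smooth. An equation holds \emph{weakly} if it holds against all test tensors. A tensor is \emph{moderate} if its norm is at most $C(1+r)^C\delta^{-3/2}$.
\end{defn}

The operator $\Delta$ preserves test tensors. So do the adjoints of $\dv$ and $\iota$, which are built from $\bar\partial_l$ and $w_l$. Indeed, $\bar\partial_1$ and $w_1$ raise $a$ by one, and preserve the required form unless $-1<a<0$. For components $ij\bar m$ we have $\sigma\in\{-1,0,1,2\}$, and $q\ge2$ excludes this range. Thus we may apply $\dv$ and $\iota$ to weak equations.

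We will use logarithmic cutoffs $\chi(\log\varrho/\log\epsilon)$ which vanish near the mirror. As $\epsilon\to0$, their gradients tend to zero in $L^2$ and their Laplacians tend to zero in $L^1$. They show that test tensors lie in the domain of the Friedrichs extension of $\Delta$. They also show that a bounded harmonic tensor in such a chart is weakly harmonic.

\begin{lemma}\label{unique}
Let $Z$ be moderate, with $\Delta Z=\lambda Z$ weakly. Suppose that $\lambda>0$, or that $\lambda=0$ and $|Z|$ is homogeneous of degree $-1$ in $r$. Then $Z=0$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{sub}
\int|Z|\,(\Delta\eta-\lambda\eta)\ge0
\end{equation}
for all smooth $\eta\ge0$ on $M/W$ which have bounded support and for which $\eta,\nabla\eta,\Delta\eta$ are bounded. Functions of the distance to the center of a chart provide partitions of unity of this kind, so the claim is local on $V/W$. Away from the mirrors it is Kato's inequality.

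Near a generic point of a mirror, mollify $Z$ in $w'$ and take Fej\'er means in $\vartheta$. These approximations converge in $L^1$, so we may assume that $Z$ has finitely many modes and that all its $w'$-derivatives are $O(\varrho^{-3/2})$. The coefficient $F$ of a mode $e^{ia\vartheta}$ then satisfies
\[ \partial_\varrho\big(\varrho^{2|a|+1}\partial_\varrho(\varrho^{-|a|}F)\big)=O(\varrho^{|a|-1/2}). \]
Testing against $\varrho^{|a|}e^{ia\vartheta}$ times a cutoff shows that $\varrho^{2|a|+1}\partial_\varrho(\varrho^{-|a|}F)$ tends to zero with $\varrho$. Integrating twice, we find that $F$ is bounded. Logarithmic cutoffs now give \eqref{sub}.

In a chart with $\dim V_0\ge2$, we may assume \eqref{sub} away from $L$, by induction on $\dim V_0$. Multiply $\eta$ by a cutoff $\chi(r_0/\epsilon)$. By homogeneity the error is at most
\[ C\epsilon^{-2}\int_{r_0\le2\epsilon}\delta^{-3/2}=O(\epsilon^{1/2}). \]
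This proves the claim.

If $\lambda>0$, take $\eta=\exp(-\epsilon\sqrt{1+r^2})$, which is allowed by polynomial growth. For small $\epsilon$ we have $\Delta\eta\le\lambda\eta/2$, so $Z=0$. If $\lambda=0$, take $\eta$ radial and supported in an annulus, and integrate by parts in $r$. Since $4\Delta r^{-1}=(3-2n)r^{-3}<0$, again $Z=0$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Call a tensor \emph{positive} if at each point it is a finite sum of terms $\alpha\otimes\alpha\otimes\bar\alpha\otimes\bar\alpha$, with $\alpha$ of type $(1,0)$. These form a closed convex cone, on which the norm is at most the trace $\sum|\alpha|^4$.

Near a generic point of $H$, put $\hat k=k_H/(1-tk_H)$ and
\[ \Xi=\hat k\,\log|w_1|^2\;dw_1\otimes dw_1\otimes d\bar w_1\otimes d\bar w_1 . \]
The weak Laplacians $\Delta\Xi$ fit together to a tensor-valued measure $\mu$ on the mirrors. Since $w_1=0$ there, $\iota\mu=0$. Regard $\Theta$ as the covariant tensor $h(\Theta_XY,Z)$. In this chart $\Theta_0=\dv\Xi$. The components of $v$ are holomorphic functions of $(w_1^q,w')$, multiplied by $w_1$ in the normal direction, so $\nabla^2v$ is bounded and harmonic. Hence, weakly,
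\begin{equation}\label{source}
\Delta\Theta=\dv\mu .
\end{equation}

\emph{Step 1: a positive solution of $(\lambda-\Delta)\Pi_\lambda=\mu$, for $\lambda>0$.}
The function $\psi=\sum k_H\log|\alpha_H|^2$ is pluriharmonic on $M$. Put $\tau=\partial\psi$. Let $\chi$ be smooth and convex, with $\chi(x)=\max(x,0)$ for $|x|\ge1$, and put $\psi_j=\chi(\psi+j)-j\ge\psi$. Near a generic point of $H$, we have $\psi=\hat k\log|w_1|^2+O(1)$ and $\tau=\hat k\,dw_1/w_1+O(1)$. So the positive tensors
\[ (\Delta\psi_j)\,|\tau|^{-4}\,\tau\otimes\tau\otimes\bar\tau\otimes\bar\tau \]
converge weakly to $\mu$. Multiply them by cutoffs which exhaust $M\setminus\{\tau=0\}$ quickly enough. This gives smooth, compactly supported, positive tensors $\mu_j\to\mu$ with $\tr\mu_j\le\Delta\psi_j$.

Let $\Gamma_\lambda=(\lambda-\Delta)^{-1}$ be the Friedrichs resolvent. In a parallel frame on the universal cover, it is integration against the minimal positive Green function. It therefore preserves positivity and commutes with the trace. For suitable constants independent of $j$, the function
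\[ u_j=C_\lambda+C\log(1+r^2)-\psi_j \]
is positive and satisfies $(\lambda-\Delta)u_j\ge\Delta\psi_j$. Using $\psi_j\ge\psi$ and the lower bound on $|\alpha_H|$, we obtain
\begin{equation}\label{bound}
|\Gamma_\lambda\mu_j|\le\Gamma_\lambda\tr\mu_j\le u_j\le C'_\lambda(1+r)^{C}\delta^{-1/2}.
\end{equation}
By the resolvent identity,
\[ |\partial_\lambda\Gamma_\lambda\mu_j|\le\Gamma_\lambda^2\tr\mu_j\le\tfrac2\lambda\,\Gamma_{\lambda/2}\tr\mu_j, \]
so the derivative obeys a bound of the same form.

By interior estimates a subsequence converges on $M/W$, locally uniformly in $\lambda$, to a positive weak solution $\Pi_\lambda$. It is the only moderate one, by Lemma \ref{unique}. Since $\mu$ is homogeneous of degree $-2$, it follows that $\Pi_\lambda(w)=\Pi_1(\sqrt\lambda\,w)$ in parallel frames along rays. In particular $\Pi_\lambda$ is smooth in $\lambda$, and both $\Pi_\lambda$ and $\partial_\lambda\Pi_\lambda$ satisfy the final bound in \eqref{bound}.

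\emph{Step 2: integration in $\lambda$.}
Put $D_\lambda=\dv\Pi_\lambda$. Gradient estimates on immersed flat balls of radius $\min(\delta/2,1)$ show that $D_\lambda$ and $\partial_\lambda D_\lambda$ are moderate. They are also the weak divergences of $\Pi_\lambda$ and $\partial_\lambda\Pi_\lambda$, since by \eqref{bound} the boundary terms at $\varrho=\epsilon$ are $O(\epsilon^{1/2})$. Thus, weakly,
\[ (\lambda-\Delta)D_\lambda=\dv\mu,\qquad(\lambda-\Delta)\partial_\lambda D_\lambda=-D_\lambda=(\lambda-\Delta)\iota\Pi_\lambda . \]
Lemma \ref{unique} gives $\partial_\lambda D_\lambda=\iota\Pi_\lambda$.

Along a ray in $M$ the distance $\delta$ grows linearly. So \eqref{bound} and the mean value formula for $\Delta\Pi_1=\Pi_1$ show that, at each point, $\Pi_\lambda$ and $D_\lambda$ decay exponentially in $\sqrt\lambda$. For $\lambda\le1$, scaling gives $|\Pi_\lambda|\le C\lambda^{-1/4}(1+r)^C\delta^{-1/2}$. Therefore $\Pi=\int_0^\infty\Pi_\lambda\,d\lambda$ is a well-defined positive tensor, and
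\[ D_0:=\lim_{\lambda\to0}D_\lambda=D_1-\int_0^1\iota\Pi_\lambda\,d\lambda=-\iota\Pi . \]
The middle expression shows that $D_0$ is moderate and that the convergence is dominated. Hence $\Delta D_0=-\dv\mu$ weakly. Both $D_0$ and $\Theta$ are homogeneous of degree $-1$. By \eqref{source} and Lemma \ref{unique}, $D_0+\Theta=0$. That is, $\Theta=\iota\Pi$.

\emph{Step 3: conclusion.}
At a given point write $\Pi=\sum\alpha\otimes\alpha\otimes\bar\alpha\otimes\bar\alpha$. Since $\Theta_XR=\frac c\nu X$,
\[ |h(\Theta_XX,R)|=\Big|\sum\alpha(X)^2\,\overline{\alpha(R)}^{\,2}\Big|\le\sum|\alpha(X)|^2|\alpha(R)|^2=h(\Theta_XR,X)=\frac c\nu|X|^2 . \]
This proves the proposition.\qed

\subsection{The limit $\nu\to0$}

\begin{lemma}\label{limit}
Suppose that $k\in\AC$ and $c=1$. Then $|h(\Theta_XX,R)|\le C|X|^2$ for all $t\in[0,1)$ and all $X$ with $h(X,R)=0$. The constant is locally uniform in $k$.
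\end{lemma}

\begin{proof}
By homogeneity and Proposition \ref{key}, it suffices to work in the chart at a point $x_0\ne0$, with $t$ near $1$. The chart extends to $t=1$, where $b$ has kernel $\C x_0$. So the covector $\gamma=b(\cdot,x_0)/\nu$ extends analytically to $t=1$. By \eqref{local},
\begin{equation}\label{radius}
r^2=r_0^2+b(y,y)+2\re\gamma(y)+\gamma(x_0)/\nu .
\end{equation}

We claim that $\gamma(x_0)\ne0$ at $t=1$. By \eqref{radius} this number is $\lim\nu r^2$, which is locally constant on $V\setminus0$, hence constant. If it were zero, $r^2$ would converge to a continuous function on $V\setminus0$, homogeneous of degree zero. That function has a maximum. But the right side of \eqref{radius} has no local maximum at the center of a chart, because $n\ge2$ forces $V_0\ne0$ or $b\ne0$. This proves the claim.

Consequently $b+|\gamma|^2$ is uniformly positive definite on $L$. By \eqref{local},
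\[ h(\Theta_XX,R)=h((\Theta_0)_XX,R_0)-h(\nabla^2_{X,X}v,R_0)-\big(b(\cdot,y)+\gamma\big)(\nabla^2_{X,X}v^L). \]
Proposition \ref{key} for the factors of $W_0$, together with Lemma \ref{est}, bounds this by $C(|X|^2+|\gamma(X)|^2)$. If $h(X,R)=0$, then $|\gamma(X)|=|h(X,R_0+y)|\le C|X|$.
\end{proof}

\subsection{Proof of Theorem \ref{shrink}}

We use the flow of the time-dependent field
\[ \xi=-\tfrac12TR-\tfrac c\nu R, \]
which commutes with $W$ and with scalars of modulus one. Since $\dot R=\frac c\nu R$, we have $(\partial_t+\xi)r^2=0$. So $r$ is constant along trajectories.

We first check that the flow exists on $M$, forwards and backwards, over any compact interval of parameters. If not, some trajectory accumulates in finite time at a point $x_0\ne0$ of a mirror. In the chart at $x_0$ its velocity is $\xi+v$. Let $\xi_0$ be the sum of the fields $\xi$ of the factors $V_i$. It is tangent to $V_0$ and satisfies $(\partial_t+\xi_0)r_0^2=0$. By \eqref{local} and Lemma \ref{est}, the field $\xi+v-\xi_0$ is bounded, and its inner product with $R_0$ is
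\[ h(v,R_0)-\tfrac12h(\nabla_Rv,R_0)-\tfrac12h(R,\nabla_{R_0}v)+O(r_0^2). \]
The fields $v$, $\nabla_Rv$ and $\nabla_{R_0}v$ are invariant and holomorphic, so their $V_0$-components are $O(r_0)$. The $L$-component of $\nabla_{R_0}v$ is invariant and vanishes on $L$, so it is $O(|x|^2)=O(r_0^2)$. The whole expression is therefore $O(r_0^2)$.

Along the trajectory we conclude that $|\dot y|\le C$ and $|\dot r_0|\le Cr_0$. So it eventually stays in the chart, with $r_0$ bounded away from zero. This is a contradiction.

Differentiating $\nabla h=0$ in $t$ gives $\nabla_XT=-\Theta_X-\Theta_X^*$. The derivative of the metric along the flow is thus
\begin{equation}\label{gdot}
\dot g(X,X)=h(TX,X)+2\re h(\nabla_X\xi,X)=-\tfrac c\nu|X|^2+\re h(\Theta_XX,R).
\end{equation}
By Proposition \ref{key}, $-\frac{2c}\nu g\le\dot g\le0$, which is \eqref{mono}.

For \eqref{rate}, rescale $k$ and $t$ so that $c=1$. A vector tangent to $\Sph_t$ has the form $X=X'+aiR$, with $a$ real and $h(X',R)=0$. Then
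\[ h(\Theta_XX,R)=h(\Theta_{X'}X',R)-a^2/\nu. \]
Lemma \ref{limit} and \eqref{gdot} give $\dot g\le(C-1/\nu)g$, which integrates to \eqref{rate}.\qed

\part{Fillings and their diagrams}

\section{Finite Coxeter groups}\label{sec-finite}

\subsection{A criterion for $\CAT(1)$}

Call two paths \emph{$\ell$-homotopic} if they are homotopic, with fixed endpoints, through paths of length at most $\ell$. Local geodesics are parametrized at constant speed. The next lemma goes back to Alexander--Bishop \cite{AB} and Bowditch \cite{Bo}. Our spaces are not locally compact, so we recall the argument, using the patchwork construction of \cite{AKP}.

\begin{lemma}\label{straight}
Let $Y$ be a complete, locally $\CAT(1)$ length space, and let $\ell<\pi$. Every path of length at most $\ell$ is $\ell$-homotopic to exactly one local geodesic. If local geodesics of length less than $\pi$ are determined by their endpoints, then $Y$ is $\CAT(1)$.
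\end{lemma}

\begin{proof}
Cover a local geodesic $\gamma$ of length less than $\pi$ by a chain of small closed convex balls, and glue consecutive balls along their intersections. By Reshetnyak's theorem the result is $\CAT(1)$. It maps to $Y$ by a local isometry near the lift of $\gamma$, and that lift is a geodesic. Hence the local geodesics near $\gamma$ are parametrized by their endpoints. Their length is 1-Lipschitz in each endpoint. They are themselves Lipschitz in the endpoints, with a constant depending only on a bound below $\pi$ for their length.

So the endpoint map, from the space of such local geodesics issuing from a point, is a local homeomorphism. By these estimates and completeness, each path of length at most $\ell$ lifts, starting at the constant geodesic. The lifted geodesics are no longer than the corresponding initial segments of the path. Replacing initial segments by them gives the required homotopy. A local geodesic lifts to its own initial segments, so uniqueness follows from the monodromy theorem.

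Under the last hypothesis, points at distance less than $\pi$ are joined by unique geodesics, which vary continuously. Apply \cite[II.4.9]{BH}.
\end{proof}

\begin{lemma}\label{criterion}
Let $d_t$ be complete, locally $\CAT(1)$ length metrics on $Y$, such that
\[ d_{t'}\le d_t\le\frac{\nu(t)}{\nu(t')}d_{t'}\qquad(t\le t') \]
for a positive continuous function $\nu$. Suppose that either
\begin{enumerate}
\item $t\in[0,t_*]$ and $d_{t_*}$ is $\CAT(1)$; or
\item $t\in[0,t_*)$, $Y$ is simply connected, and $d_t\le o(1)\,d_0$ as $t\to t_*$.
\end{enumerate}
Then every $d_t$ is $\CAT(1)$. In case (2), $Y$ is weakly contractible.
\end{lemma}

\begin{proof}
Take two $d_t$-local geodesics of length at most $\ell<\pi$ with the same endpoints. They are $\ell$-homotopic for some $d_{t'}$ with $t'\ge t$. In case (1) this follows from Lemma \ref{straight}. In case (2), choose a homotopy through paths of bounded length, using piecewise geodesics, and let $t'$ approach $t_*$.

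Now decrease $t'$ to $t$ in finitely many steps, each changing lengths by a factor less than $\pi/\ell$. After a step, the two paths are $\ell'$-homotopic for some $\ell'<\pi$. They still have length at most $\ell$. By Lemma \ref{straight} they are $\ell$-homotopic to the same local geodesic, hence to each other. At the parameter $t$ we conclude that they coincide. So $d_t$ is $\CAT(1)$.

In case (2), every compact set lies in a $d_t$-ball of radius less than $\pi$ for some $t$, and such a ball is contractible.
\end{proof}

\subsection{The constant $N$}

Return to the Coxeter system and weights of the introduction. If $I\subset J$ belong to $\IC$, then $c_I\le c_J$. Suppose that $I\ne J$ and $c_I=c_J\ge1$. Then each root of $W_J$ of positive weight belongs to $W_I$ or is orthogonal to its roots. So the roots of positive weight form a reducible union of $W_J$-orbits. By the classification they form $A_1^n\subset B_n$, and $c_J\ge1$ forces $J$ to be exceptional.

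For fillable $J$ we therefore have $k/c_J\in\AC$. As $p$ varies these points stay in a compact subset of $\AC$, because each weight lies in $\{0\}\cup[\frac13,1]$. So there are constants $\epsilon\in(0,1]$ and $C_0\ge1$, depending only on $(W,S)$, such that for all fillable $J$ the estimate \eqref{rate} holds and
\[ 1-c_I/c_J\ge\epsilon\qquad(I\in\IC,\ I\subsetneq J). \]
We set $N=4C_0^2/\epsilon$. From now on, $p$ is $N$-deep.

\subsection{Completed covers}

Let $J$ be finitary, and let $t\in[0,1]$ be such that $tk$ is elliptic for $W_J$. Write $V_J$ and $M_J$ for the representation and the mirror complement of $W_J$. Let $X_{J,t}$ be the completion, for $h_{tk}$, of the $G_J$-cover of $M_J/W_J$. It is a Euclidean cone, and it is the product of the cones of the irreducible factors.

For $J\in\IC$ of rank at least two, let $G'_J$ be defined like $G_J$ but without the relation $z_J^{p_J}$. Let $Y_t$ be the completion of the $G'_J$-cover of $\Sph_t/W_J$, with its length metric $d_t$. Multiplication by $e^{i\theta}$ lifts to a flow on $Y_t$, which we call the \emph{Hopf flow}. Its map at time $\pi$ or $2\pi$ is the deck transformation $z_J$.

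\begin{thm}\label{finite}
Let $J\in\IC$.
\begin{enumerate}
\item The maps $G_I\to G_J$ are injective for all $I\subset J$.
\item The cone $X_{J,t}$ is $\CAT(0)$, provided that $1-tc_J\ge\epsilon$ in the case where $|J|\ge2$ and $p_J<\infty$.
\item If $c_J<1$, then $G_J$ is finite and $X_{J,1}=\C^{|J|}$.
\item If $J$ is fillable, then $Y_0$ is weakly contractible, and the Hopf flow on it is free and proper.
\end{enumerate}
\end{thm}

\begin{proof}
We use induction on $n=|J|$. If $n=1$, then $X_{J,t}$ is a two-dimensional cone of angle $\pi p_s(1-tk_s)\ge2\pi$, with equality when $p_s<\infty$ and $t=1$. If $J$ is exceptional, then $G_J=\Z\wr S_n$ with its usual presentation, and $X_{J,t}$ is a product of $n$ cones of infinite angle. The theorem is clear in these cases, and we exclude them.

\emph{Step 1: the groups $G_I$ with $I\subsetneq J$ embed in $G'_J$.}
Suppose first that $c_J<1$, so that only relations of rank one occur. By (3) for smaller ranks, the charts make the completion of $\Sph_1/W_J$ a compact spherical orbifold, with local groups $G_I$ and fundamental group $G'_J=G_J$. Such an orbifold is a quotient of the round sphere \cite[III.$\mathcal G$.1.13]{BH}. This gives the embedding, and also (3).

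If $J$ is fillable, we use the developability theorem \cite[III.$\mathcal G$.2.15]{BH} in the following form. Let a compact connected length space $Q$ be covered by charts $O/\Gamma$, where $O$ is an open ball in a complete $\CAT(0)$ space and $\Gamma$ acts isometrically. Suppose that points of charts with the same image in $Q$ are centers of balls isometric over $Q$. Suppose also that every germ of an isometry over $Q$ between these balls extends uniquely. Then $Q$ is the quotient of a space which is locally isometric, over $Q$, to the charts.

Put $t_*=1/c_J$. By Lemma \ref{form}, $h_{t_*k}$ descends to a flat metric on $\PP(M_J)$. Take $Q=\PP(V_J)/W_J$. At $[x_0]$, where $x_0$ has stabilizer conjugate to $W_I$, take a small ball in
\[ X_{I,t_*}\times(L/\C x_0), \]
and let $\Gamma$ consist of all lifts of the stabilizer of $[x_0]$. These lifts exist because $p$ is invariant under conjugation. The product is $\CAT(0)$ by (2) and the choice of $\epsilon$. The charts are locally isometric over $Q$ by (1) for smaller ranks. Germs extend uniquely because the regular parts of the balls are connected regular coverings of the same orbifold.

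The resulting space is an orbifold covering over $\PP(M_J)/W_J$. Pull it back to a covering of $M_J/W_J$. For $I\subsetneq J$, an element of $B_{W_I}$ has trivial monodromy exactly when it is trivial in $G_I$. So the monodromy factors through $G'_J$ and is faithful on $G_I$.

\emph{Step 2: the spaces $Y_t$ are $\CAT(1)$.}
By Step 1 and \eqref{local}, $Y_t$ is locally isometric to unit spheres of cones $X_{I,t}\times L$. These cones are $\CAT(0)$ by induction. So $Y_t$ is locally $\CAT(1)$, by Berestovskii's theorem \cite[II.3.14]{BH}.

It is also simply connected. Small balls are contractible, and their regular parts are connected and dense, so any loop can be moved into the regular part. The fundamental group of that part is generated by conjugates of the $z_I^{p_I}$ with $I\ne J$. Each of these is represented by a loop in a small ball.

The maps of Theorem \ref{shrink} lift to the covers and extend to the completions. We may thus regard the $d_t$ as metrics on one space. Apply case (1) of Lemma \ref{criterion} if $c_J<1$. If $J$ is fillable, apply case (2), using \eqref{rate}. This shows that $Y_t$ is $\CAT(1)$, and proves the first half of (4). If $p_J=\infty$, it also completes (1) and (2).

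\emph{Step 3: filling.}
Let $J$ be fillable. In the chart at $x_0$, the Hopf orbit through $x_0$ runs along a great circle in the unit sphere of $L$. So the Hopf orbits are local geodesics of speed $\nu(t)$. By Step 2,
\[ d_t(x,e^{i\theta}x)=\nu(t)|\theta|\qquad\text{if }\ \nu(t)|\theta|\le\pi. \]
If $\nu(t)|\theta|\ge\pi$, choose $t'\ge t$ with $\nu(t')|\theta|=\pi$. Then $d_{t'}(x,e^{i\theta}x)=\pi$, so \eqref{mono} and \eqref{rate} give
\begin{equation}\label{displace}
d_t(x,e^{i\theta}x)\ge\max\Big(\pi,\ C_0^{-1}\sqrt{\pi\nu(t)|\theta|}\Big).
\end{equation}
This completes (4).

Suppose that $p_J<\infty$ and $\nu(t)\ge\epsilon$. A nonzero power of $z_J^{p_J}$ is a Hopf map with $|\theta|\ge\pi N$. By \eqref{displace} it moves every point by at least $2\pi$. Each $G_I$ with $I\ne J$ fixes a point of $Y_t$, so it meets $\langle z_J^{p_J}\rangle$ trivially. This gives (1).

Finally, take two local geodesics of length less than $\pi$ in $Y_t/\langle z_J^{p_J}\rangle$ with the same endpoints. Their lifts from a common point end less than $2\pi$ apart, hence at the same point. So they coincide. By Lemma \ref{straight} the quotient is $\CAT(1)$, and its cone $X_{J,t}$ is $\CAT(0)$.
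\end{proof}

\section{The contractible manifold}\label{sec-manifold}

We now prove Theorem \ref{contractible}. Write $\YC_J$ and $\ZC_J$ for the spaces attached to $(W_J,J)$.

\subsection{Finite type}\label{subsec-finitetype}

Three properties follow directly from the definition of $\YC$. It is compatible with products. Over a neighborhood of a point with stabilizer $W_I$, it agrees with $\YC_I\times L$. If $J\in\IC$ and $c_J\ge1$, then $\YC_J$ is a tautological line bundle over its fiber above the origin, while $\YC_J=V_J$ if $c_J<1$. In particular, $\YC$ is smooth.

\begin{prop}\label{Zfinite}
For finitary $J$, the space $\ZC_J$ is a contractible complex manifold.
\end{prop}

\begin{proof}
We use induction, and may assume that $J$ is irreducible. If $c_J<1$, then $\ZC_J=\C^{|J|}$ by Theorem \ref{finite}(3). If $J$ is exceptional, or has rank one with $p_s=\infty$, then $\ZC_J=\C^{|J|}$ is the universal cover of $(\C^\times)^{|J|}$. So let $J$ be fillable.

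Let $\ZC'$ be defined like $\ZC_J$, but using $G'_J$ and only over $V_J\setminus0$. It maps to the punctured cone over $Y_0$. The proper parabolic subgroups embed in $G'_J$. Hence the preimage of a small ball about a point of type $I$ is the part of $\ZC_I\times L$ lying over a ball about the origin. Real dilations show that this part is homotopy equivalent to $\ZC_I\times L$, so it is a contractible manifold. A map which is a weak equivalence over each member of a basis of open sets is a weak equivalence \cite[Theorem 6]{Mc}. By Theorem \ref{finite}(4), $\ZC'$ is a contractible manifold.

Scalar multiplication lifts to a holomorphic action of $\C$ on $\ZC'$. This action is free and proper, again by Theorem \ref{finite}(4). Thus $\ZC'/\C$ is a contractible complex manifold, and $z_J$ has infinite order in $G'_J$.

The element $z_J$ lies in the local monodromy group of every point of $\YC_J/W_J$ above the origin. If $p_J=\infty$, these points are therefore omitted, and $\ZC_J=\ZC'$.

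If $p_J<\infty$, the part of $\ZC_J$ over $V_J\setminus0$ is $\ZC'/\langle z_J^{p_J}\rangle$, a principal $\C^\times$-bundle over $\ZC'/\C$. The local monodromy group at a point of the zero section of $\YC_J$ contains, with finite index, that of the nonzero points on the same line. So one is finite exactly when the other is. The associated line bundle over $\ZC'/\C$ is thus a smooth branched cover of the required open subset of $\YC_J/W_J$. By uniqueness of normal extensions it is $\ZC_J$, and it is contractible.
\end{proof}

\subsection{Arbitrary type}

The \emph{Deligne complex} of $G$ is the realization of the poset of cosets $gG_J$, with $J$ finitary. We give its fundamental domain the metric of the chamber of the Davis complex. The following deduction is that of \cite{Al} and \cite{CD}, applied to the filled cones.

\begin{prop}\label{deligne}
The groups $G_J$ with $J$ finitary embed in $G$, and the Deligne complex is $\CAT(0)$.
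\end{prop}

\begin{proof}
Let $C_J$ be the closed real chamber of $W_J$. Its preimage in $X_{J,0}$ is $(G_J\times C_J)/{\sim}$, where copies of the face of type $I$ are identified along cosets of $G_I$. The maps $x+iy\mapsto x+i\tau y$, for $0<\tau\le1$, preserve $M_J$ and are equivariant and 1-Lipschitz. Their lifts converge as $\tau\to0$ to a 1-Lipschitz retraction of $X_{J,0}$ onto this preimage. By Theorem \ref{finite}(2), the preimage is convex and $\CAT(0)$.

By Theorem \ref{finite}(1), the $G_J$ form a simple complex of groups over the Davis chamber. Its direct limit is $G$. The Davis complex is $\CAT(0)$ \cite{Mo}, so the fixed set $F$ of $W_J$ in it is also $\CAT(0)$. Every Coxeter cell meeting $F$ is $W_J$-invariant. Hence, near a point with stabilizer $W_J$, the chamber is isometric to $C_J\times F$. The local development there is modeled on
\[ \big((G_J\times C_J)/{\sim}\big)\times F, \]
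which is $\CAT(0)$. A nonpositively curved simple complex of groups over a simply connected base is strictly developable, and its development is $\CAT(0)$ \cite[II.12.28]{BH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contractible}]
Taking real parts gives a map $\ZC\to U/W$. Identify $U/W$ with the union of the faces of finitary type of the fundamental chamber. For $J$ finitary, let $O_J$ be the open set where the stabilizer lies in $W_J$. These sets cover $U/W$, and $O_J\cap O_{J'}=O_{J\cap J'}$.

The tube $W_JO_J+iV_\R$ is convex, contains a $W_J$-fixed point, and meets only the mirrors of $W_J$. Since $G_J$ embeds in $G$, the preimage of $O_J$ in $\ZC$ has components indexed by $G/G_J$. Each is the part of $\ZC_J\times V^{W_J}$ lying over this tube. By dilation and Proposition \ref{Zfinite}, each is a contractible manifold.

So $\ZC$ is a manifold, weakly equivalent to the homotopy colimit of the sets $G/G_J$. This homotopy colimit is the Deligne complex, which is contractible.
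\end{proof}

\section{Diagrammatics for fillings}\label{sec-diag}

We use the dictionary between diagrams and cells from \cite{EW}. The category $\Gd$ belongs to a 3-complex $\XC$ with fundamental group $G$, and $\Gd\to\Omega G$ is an equivalence if and only if $\pi_2(\XC)=0$. The subcomplex $\XC_B$ belonging to $\Bd$ is the 3-skeleton of the Salvetti complex. The remaining cells are a 2-cell for each $\varepsilon_I$ and a 3-cell for each sliding relation. We compare these cells with the branch divisor of $\ZC$.

\subsection{The branch divisor}

For a flat $L$, let $L^\circ\subset L\cap\UC$ be the set of points lying on no mirrors except those containing $L$. Let $M_L$ be the mirror complement in the reflection representation of the pointwise stabilizer of $L$.

Let $\Sigma\subset\ZC$ be the preimage of the sets $L^\circ\times\PP(M_L)\subset\YC$ with $p_L<\infty$, and put $\ZC^\circ=\widetilde M\cup\Sigma$. In \S\ref{subsec-finitetype} we built $\ZC$ locally from products and line bundles. That description shows that $\ZC\setminus\ZC^\circ$ is analytic of complex codimension at least two. It also shows that $\Sigma$ is a smooth closed hypersurface in $\ZC^\circ$, whose meridians are the conjugates of the $z_I^{p_I}$. By Theorem \ref{contractible} and general position,
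\begin{equation}\label{H2}
H_2(\ZC^\circ)=0.
\end{equation}

Let $\Lambda$ be the graph with a vertex $(g,I)$ for each $g\in G$ and each $I$ with $p_I<\infty$. It has an edge from $(g,I)$ to $(gu_{I,s},I')$, labeled $u_{I,s}$, for each sliding relation.

\begin{lemma}\label{ribbon}
There is a map from $\Lambda$ to a punctured tubular neighborhood of $\Sigma$, under which each edge projects to a loop in $M/W$ representing its label. It induces an isomorphism $H_0(\Lambda)\to H_0(\Sigma)$ and a surjection $H_1(\Lambda)\to H_1(\Sigma)$.
\end{lemma}

\begin{proof}
We use the open real chamber as the base point of $M/W$. The punctured neighborhood is the pullback of $\widetilde M$ to
\[ \NC=\Big(\coprod_{p_L<\infty}L^\circ\times M_L\Big)\Big/W, \]
where $(y,x)$ maps to $y+x$ after shrinking $x$. The space $\NC$ fibers over $(\coprod L^\circ)/W$, with fibers $M_I/W_I$. We first map $\Lambda/G$ to $\NC$.

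Send the vertex $I$ to a point $(y,x)$, with $y$ in the open face of type $I$ of the chamber and $x$ in the open chamber of $W_I$. Send the edges with $s\in I$ to the standard generators of the fundamental group of the fiber.

For $s\notin I$, put $J=I\cup\{s\}$. Move $y$ close to the face of type $J$, and multiply the $V_J$-components of $y$ and $x$ by $e^{i\theta}$, for $0\le\theta\le\pi$. After applying $w_J$ we arrive at the vertex $I'$. This path represents $\Delta_J$ in $M/W$. Precede it by the loop $\Delta_I^{-1}$ in the fiber, to obtain a path representing $u_{I,s}$.

Now $L^\circ$ is the complement of a locally finite complexified real arrangement in a convex tube. By general position, its paths between real chambers are generated by half-turns around walls. Modulo $W$, these chambers are the vertices $I$, and these half-turns are the projections of the paths just constructed. So $\Lambda/G$ meets every component of $\NC$, and every path in $\NC$ between vertices is homotopic to an edge path.

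Both properties pass to the $G$-covers. The punctured neighborhood fibers over $\Sigma$ with connected fibers, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $K$ be the kernel of $B_W\to G$. Let $\widetilde\XC$ be the universal cover of $\XC$, and let $\widetilde\XC_B$ be the preimage of $\XC_B$. Theorem \ref{contractible} for $p\equiv\infty$ says that $M/W$ is aspherical. Hence
\[ H_i(\widetilde\XC_B)=H_i(\widetilde M)=H_i(K)\qquad(i\le2). \]

By \eqref{slide}, the cellular chain complex of $(\widetilde\XC,\widetilde\XC_B)$ is that of $\Lambda$, shifted by two. The Thom isomorphism likewise identifies $H_{i+2}(\ZC^\circ,\widetilde M)$ with $H_i(\Sigma)$. We obtain exact sequences
\begin{gather*}
H_1(\Lambda)\to H_2(K)\to H_2(\widetilde\XC)\to H_0(\Lambda)\to H_1(K),\\
H_1(\Sigma)\to H_2(K)\to H_2(\ZC^\circ)\to H_0(\Sigma)\to H_1(K).
\end{gather*}

Let $\tilde g\in B_W$ lift $g$. In the first sequence, the vertex $(g,I)$ maps to the class of $\tilde gz_I^{p_I}\tilde g^{-1}$. This is the meridian of the corresponding component of $\Sigma$.

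A closed edge path at $(g,I)$ has a label $b\in K$ which commutes with $z_I$. The diagrams $\beta$ along the path glue to a torus. So the path maps to the class in $H_2(K)$ of the commuting pair
\[ \big(\tilde gz_I^{p_I}\tilde g^{-1},\ \tilde gb\tilde g^{-1}\big). \]
The tube around the corresponding loop in $\Sigma$ is a torus given by the same pair. Thus the outer maps of the two sequences agree, up to sign, under the maps of Lemma \ref{ribbon}.

By \eqref{H2} and Lemma \ref{ribbon}, the map $H_1(\Lambda)\to H_2(K)$ is surjective and the map $H_0(\Lambda)\to H_1(K)$ is injective. Therefore $\pi_2(\XC)=H_2(\widetilde\XC)=0$.\qed

\end{document}
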